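\documentclass[3p]{elsarticle}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{eg}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bk}{\mathbf{k}}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{frontmatter}
\title{Mean curvature flow past Lagrangian neck pinches in a hyperk\"ahler $4$-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We first prove that neck pinches of the Lagrangian mean curvature flow in a hyperk\"ahler $4$-manifold can always be perturbed away, although they can be stable among Lagrangian flows. If the initial surface is slightly deformed in any direction outside finitely many hyperplanes, then its mean curvature flow stays smooth for a definite time beyond the singular time. Next, we prove long time existence and convergence to a holomorphic curve for an open set of symplectic spheres with arbitrarily thin necks in a K3 surface. The closure of this set contains Lagrangian connected sums, whether or not they are stable in the sense of Thomas and Yau. The main tool is a quaternionic identity for the complex phase map.
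\end{abstract}

\begin{keyword}
mean curvature flow\sep hyperk\"ahler manifold\sep complex phase map\sep neck pinch\sep holomorphic curve
\MSC[2020] 53E10, 53C26, 53D12
\end{keyword}
\end{frontmatter}

\section{Introduction}

Let $\Sigma$ be a closed oriented surface and $M$ a Riemannian manifold. A family of immersions $F:\Sigma\times[0,T)\to M$, with images $\Sigma_t$, is a mean curvature flow (MCF) if
\begin{align*}
\frac{\partial F}{\partial t}=\bH,\qquad F(\cdot,0)=F_0,
\end{align*}
where $\bH$ is the mean curvature vector. When the maximal time $T$ is finite, the second fundamental form $\bB$ blows up. The singularity is of Type I if $(T-t)\abs{\bB}^2$ stays bounded, and of Type II otherwise. Huisken \cite{Hui} showed that Type I singularities are modelled on self-shrinkers. For hypersurfaces, the work of Colding-Minicozzi \cite{CM} and Chodosh-Choi-Mantoulidis-Schulze \cite{CCMS} shows that many singularities disappear after a small perturbation. Much less is known in higher codimension, where the avoidance principle fails.

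For surfaces in K\"ahler-Einstein $4$-manifolds, the guiding problem is Yau's question of how to deform a symplectic surface to a holomorphic curve (cf. \cite{Wan}). Chen-Li \cite{CL} and Wang \cite{Wan} proved that symplectic surfaces stay symplectic and form no Type I singularity. The Lagrangian condition is also preserved \cite{Smo}, and Neves \cite{Nev07} excluded Type I singularities in the zero-Maslov class. In a hyperk\"ahler $4$-manifold, with K\"ahler forms $\omega_1,\omega_2,\omega_3$, both theories are governed by the \emph{complex phase map}
\begin{align*}
J=(\lambda_1,\lambda_2,\lambda_3):\Sigma\to\mathbb{S}^2,\qquad \omega_\alpha\vert_\Sigma=\lambda_\alpha\,d\mu .
\end{align*}
Leung-Wan \cite{LW} showed that $J$ follows the harmonic map heat flow. Qiu-Sun \cite{QS} ruled out Type I singularities whenever $J$ omits a closed half of a great circle. Convergence is known near a holomorphic curve, under smallness conditions that depend on a bound for $\bB$ (see Han-Li \cite{HL} and Kunikawa-Takahashi \cite{KT}). These results leave open what can be done about the Type II singularities.

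The basic Type II singularity is the neck pinch. We call a surface Lagrangian if $\lambda_3\equiv0$. A singular point $p$ at time $T$ will be called a \emph{neck pinch} if
\begin{itemize}
\item[(i)] some tangent flow at $(p,T)$ is a static union of two transverse planes of multiplicity one;
\item[(ii)] $J$ has a limit as $(F,t)\to(p,T)$.
\end{itemize}
For a zero-Maslov Lagrangian flow, (ii) follows from the monotonicity formula as soon as the two planes have the same Lagrangian angle. Neck pinches are central to the conjectures of Thomas-Yau \cite{TY} and Joyce \cite{Joy}. Examples were found by Neves \cite{Nev07} and Lotay-Oliveira \cite{LO}. For rational zero-Maslov flows, Lotay-Schulze-Sz\'ekelyhidi \cite{LSS} proved that the tangent flow is unique, and they continued the flow after the neck has broken. Recently Sz\'ekelyhidi \cite{Sze} constructed neck pinches in compact Calabi-Yau surfaces which are stable under small perturbations within this class of Lagrangian flows. Our first result is that no Lagrangian neck pinch is stable under general perturbations.

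\begin{theorem}\label{thm:remove}
Let $M$ be a complete hyperk\"ahler $4$-manifold of bounded geometry. Let $F:\Sigma\times[0,T)\to M$ be a Lagrangian MCF with finite maximal time $T$, and suppose that every singular point at time $T$ is a neck pinch. Then there are finitely many singular points $p$, and each determines a nonzero continuous linear functional $\ell_p$ on the normal vector fields along $F_0$, with the following property.

Let $F_0^\delta$ be a smooth family of immersions with $F_0^0=F_0$, whose normal velocity $V$ at $\delta=0$ satisfies $\ell_p(V)\neq0$ for all $p$. Then there are $\tau,\delta_0>0$ such that the MCF from $F_0^\delta$ is smooth on $[0,T+\tau]$ whenever $0<\abs{\delta}<\delta_0$.
\end{theorem}

The perturbation is made once, at the initial time, and $\tau$ does not depend on its size. We assume no symmetry, rationality or nondegeneracy.

The reason behind the theorem is that the neck is a conic $\{z_1z_2=c\}$, whose parameter is a \emph{complex} number. Along a Lagrangian flow that pinches, $c$ is confined to a real line, so it cannot go around $0$. Off the Lagrangian locus it can. This picture is visible in the Gibbons-Hawking reduction of \cite{LO}, where a plane curve runs into a marked point of $\mathbb{R}^3$. It is also related to the fragility of Lagrangian knotting found by Seidel \cite{Sei}, and to the instability of bubbling predicted in \cite{BW} for the harmonic map flow.

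Near a nodal curve we can follow the perturbed flow for all time. Let $(M,g_0)$ be a hyperk\"ahler K3 surface with a chosen K\"ahler form $\omega_1^0$. Let $D=D_1\cup D_2$ consist of two smooth rational curves, holomorphic for the corresponding complex structure and meeting transversally at a single point $p$. Fix holomorphic coordinates at $p$ with $D=\{z_1z_2=0\}$, and a cutoff function $\eta$ equal to $1$ near $p$. For small $c\neq0$, let $D_c$ be the sphere given by $z_1z_2=c\eta$ in the chart and by $D$ elsewhere.

An \emph{$\varepsilon$-smoothing} of $D$ is the graph $\Sigma_0$ of a normal field $u$ over some $D_c$, where
\begin{align*}
0<\abs{c}<\varepsilon,\qquad \abs{u}<\varepsilon\,d(\cdot,p),\qquad \abs{\nabla u}<\varepsilon .
\end{align*}
The circle $\abs{z_1}=\abs{z_2}$ cuts $D_c$ into two discs. We write $\Sigma_0^+$ for the part of $\Sigma_0$ over the disc that is close to $D_1$.

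A hyperk\"ahler structure is \emph{$\varepsilon$-close} to the given one if $(g,\omega_1)$ is within $\varepsilon$ of $(g_0,\omega_1^0)$ in $C^{[1/\varepsilon]}$. After rotating the triple of K\"ahler forms, any nearby structure satisfies
\begin{align}\label{eq:norm}
\int_{D_1}\omega_3=\int_{D_2}\omega_3=\int_{D}\omega_2=0 .
\end{align}

\begin{theorem}\label{thm:conv}
For every $A>0$ there is $\varepsilon>0$ with the following property. Consider an $\varepsilon$-close hyperk\"ahler structure satisfying \eqref{eq:norm} and $\int_{D_1}\omega_2\neq0$. If $\Sigma_0$ is an $\varepsilon$-smoothing of $D$ with
\begin{align}\label{eq:cone}
\max_{\Sigma_0}\abs{\lambda_3}<A\abs{\int_{\Sigma_0^+}\omega_3},
\end{align}
then the MCF from $\Sigma_0$ exists for all time. It converges smoothly to the unique $J_1$-holomorphic sphere in the class $[D]$.
\end{theorem}

The condition $\int_{D_1}\omega_2\neq0$ says that the nodal curve does not persist for the new metric. No bound on $\bB$ is required, so the neck may be arbitrarily thin. A hypothesis such as \eqref{eq:cone} is necessary, see Example \ref{eg:circle}.

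\begin{cor}\label{cor:lag}
There is $\varepsilon>0$ such that, for the hyperk\"ahler structures above, every Lagrangian $\varepsilon$-smoothing of $D$ is a smooth limit of spheres whose flows exist for all time and converge to the special Lagrangian sphere in $[D]$.
\end{cor}

This covers the Lagrangian connected sums of $D_1$ and $D_2$ in both orders. In the picture of \cite{TY}, one of the two is unstable and its Lagrangian flow should split into two spheres.

Our results have two limitations. We do not prove that neck pinches of arbitrary non-Lagrangian flows are nongeneric, and we do not treat singularities with other tangent flows.

The paper is arranged as follows. Section 2 collects preliminaries. In Section 3 we show that, along an almost holomorphic flow, a pair of transverse planes cannot degenerate to a double plane at smaller scales. Theorem \ref{thm:remove} is proved in Section 4, and Theorem \ref{thm:conv} and Corollary \ref{cor:lag} in Section 5.

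\section{Preliminaries}

Let $J_1,J_2,J_3=J_1J_2$ be the parallel complex structures of $M$, and $\omega_\alpha=\langle J_\alpha\cdot,\cdot\rangle$. We let the quaternions $\bi,\bj,\bk$ act on $TM$ as $J_1,J_2,J_3$. If $e_1,e_2$ is an oriented orthonormal frame of a surface, then $J=\lambda_1\bi+\lambda_2\bj+\lambda_3\bk$ is the unit imaginary quaternion with $e_2=Je_1$. It preserves the tangent and normal planes. An imaginary quaternion orthogonal to $J$ interchanges them.

All surfaces are immersed, and $\Sigma_t\cap U$ stands for the preimage of $U$. ``Holomorphic'' refers to $J_1$. A point $p$ is singular at time $T$ if $\abs{\bB}$ is unbounded in each neighbourhood of $p$ as $t\to T$.

\begin{lem}[cf. \cite{LW,QS}]
On any oriented surface, $\abs{\nabla J}\leq C\abs{\bB}$, $\abs{\bH}^2\leq2\abs{\nabla J}^2$, and
\begin{align}
\bH&=J\sum_k(\nabla_{e_k}J)e_k,\label{eq:H}\\
\iota_{\bH}\omega_3&=*d\lambda_3-(\lambda_1d\lambda_2-\lambda_2d\lambda_1).\label{eq:iota}
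\end{align}
Along the MCF,
\begin{align}\label{eq:heat}
(\partial_t-\Delta)J=\abs{\nabla J}^2J,\qquad (\partial_t-\Delta)\abs{\nabla J}^2\leq C(1+\abs{\bB}^2)\abs{\nabla J}^2 .
\end{align}
\end{lem}

\begin{proof}
Differentiating $JY$ gives $(\nabla_XJ)Y=\bB(X,JY)-J\bB(X,Y)$. This yields the first inequality. Its trace is \eqref{eq:H}, which yields the second.

Write $\bH=\sum u_ke_k$ with $u_k=J\times\nabla_{e_k}J$. Then $\bk u_k=-\langle\bk,u_k\rangle+\bk\times u_k$, and the $J$-component of $\bk\times u_k$ is $\nabla_{e_k}\lambda_3$. Taking the tangential part of $\bk\bH$ gives \eqref{eq:iota}.

The equation in \eqref{eq:heat} is \cite[Theorem 3.4]{LW}. The inequality follows from it by the Bochner formula.
\end{proof}

Let $f\geq0$ be a function on the flow and $\Psi\geq0$ a function on $M\times\mathbb{R}$. Then
\begin{align}\label{eq:mono}
\frac{d}{dt}\int f\Psi\,d\mu=\int\Big(\Psi(\partial_t-\Delta)f+f\,\mathcal{P}\Psi-f\Psi\abs{\bH-\bar\nabla^\perp\log\Psi}^2\Big)d\mu,
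\end{align}
where $\mathcal{P}\Psi=\partial_t\Psi+\operatorname{tr}_{T\Sigma}\bar\nabla^2\Psi+\abs{\bar\nabla^\perp\Psi}^2/\Psi$. For $r=d(p,\cdot)$, $\tau=t_0-t$ and $\rho=(4\pi\tau)^{-1}e^{-r^2/4\tau}$, we have $\abs{\mathcal{P}\rho}\leq Cr^2\rho/\tau$ near $p$. This is Huisken's monotonicity formula.

We use the following standard consequences, see \cite{Eck,Hui,Whi}.
\begin{itemize}
\item The area ratios $\mu_t(B_r)/r^2$, $r\leq1$, are bounded in terms of the initial area ratios and the initial area.
\item The Gaussian density is at least $1$ at every point reached by the flow.
\item A subsolution $f\geq0$ of the heat equation satisfies $\max f(\cdot,t+1)\leq C\int f\,d\mu_t$.
\item (White's theorem.) There is $\varepsilon_*>0$ such that Gaussian density ratios below $1+\varepsilon_*$, at a given scale in a given region, imply interior curvature bounds at that scale. In particular, singular points have density at least $1+\varepsilon_*$.
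\end{itemize}

Consider a sequence of flows $F^i$ in pointed hyperk\"ahler manifolds $(M_i,p_i)$, defined for $t\in[a_i,b_i)$. We call it \emph{asymptotically holomorphic} if
\begin{itemize}
\item $(M_i,p_i)$ converges smoothly to some $(M,p)$, and $a_i\to a$, $b_i\to b$ with $a,b$ finite;
\item the area ratios are uniformly bounded;
\item $J^i\to\bi$ uniformly on $B_R(p_i)\times[a_i,b_i)$ for each $R$.
\end{itemize}

\begin{lem}\label{lem:compact}
After passing to a subsequence, an asymptotically holomorphic sequence has a limit $Z$, which is a positive holomorphic cycle in $M$. For any $t_i\in[a_i,b_i)$, the surfaces $\Sigma^i_{t_i}$ converge to $Z$ as currents and as measures. If $t_i-a_i$ is bounded away from $0$, the convergence is smooth near every point where $Z$ has multiplicity at most one. Moreover $\iint\abs{\nabla J^i}^2\to0$ on bounded sets.
\end{lem}

\begin{proof}
By the compactness theorem for integral currents, $\Sigma^i_{a_i}$ subconverges to an integral cycle $Z$. Since $\lambda_1\to1$, the area measures converge and $Z$ is calibrated by $\omega_1$. So $Z$ is a positive holomorphic cycle \cite{Kin}.

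Apply \eqref{eq:mono} with $f=1-\lambda_1$ and $\Psi=\chi^2$, where $\chi$ is a cutoff function. By \eqref{eq:heat} we get $\iint\chi^2\abs{\nabla J}^2\to0$, and so $\iint\chi^2\abs{\bH}^2\to0$. Hence the limit measure does not depend on time. The smooth convergence follows from White's theorem.
\end{proof}

The next lemma controls the periods of a primitive of $\omega_3$. What matters is that the bound is \emph{linear} in $\lambda_3$.

\begin{lem}\label{lem:period}
Let $\psi\in C^\infty(M)$. Let $U\subset\Sigma_t$ be an open set which meets the support of $d\psi$ in a compact set, and suppose $\lambda_1\geq\frac12$ on $U$. Then
\begin{align*}
\abs{\int_U\iota_{\bH}(d\psi\wedge\omega_3)}\leq C\sup_U\abs{\lambda_3}\int_U\left(\abs{\bar\nabla^2\psi}+\abs{\bar\nabla\psi}\abs{\nabla J}\right)d\mu .
\end{align*}
\end{lem}

\begin{proof}
The function $\theta=\arctan(\lambda_2/\lambda_1)$ is defined on $U$, and $\lambda_1d\lambda_2-\lambda_2d\lambda_1=(1-\lambda_3^2)d\theta$. Also $\int_Ud\psi\wedge d\theta=0$ by Stokes' theorem. Hence \eqref{eq:iota} and an integration by parts give
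\begin{align*}
\int_U\iota_{\bH}(d\psi\wedge\omega_3)=\int_U\lambda_3\big(d\psi(\bH)+\Delta\psi\big)d\mu-\int_U\lambda_3^2\,d\psi\wedge d\theta .
\end{align*}
Now use $\Delta\psi=\operatorname{tr}_{T\Sigma}\bar\nabla^2\psi+d\psi(\bH)$ and $\abs{\bH}+\abs{\nabla\theta}\leq C\abs{\nabla J}$.
\end{proof}

By Cartan's formula, the integral in the lemma is $\frac{d}{dt}\int\psi\,\omega_3$ when $U=\Sigma_t$. It is $-\frac{d}{dt}\int_Ud\psi\wedge\alpha$ when $d\alpha=\omega_3$ near $U$.

\section{A node cannot degenerate to a double plane}

A \emph{node} of a holomorphic cycle is a point near which it consists of two smooth transverse branches of multiplicity one. A flow close to a node is close to some cone at each smaller scale around a singular point. The danger is that these cones drift slowly towards a double plane, where singularities of other kinds could form. In this section we exclude such a drift. For rational Lagrangian flows the tangent flow was controlled in \cite{LSS} by means of Lagrangian potentials, which are not available here.

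Let $F^i$ be asymptotically holomorphic, and shift time so that $b_i=0$. Put $\tau=-t$ and $r=d(p_i,\cdot)$. Identify $T_{p_i}M_i$ with $\mathbb{H}$ so that the $J_\alpha$ act by left multiplication. Let $x\in\mathbb{H}$ be normal coordinates, and trivialize $TM_i$ by radial parallel transport. In this trivialization the $J_\alpha$ still act by left multiplication, the vector field $r\bar\nabla r$ is $x$, and
\begin{align}\label{eq:dx}
dx(V)=V+O(r^2\abs{V}).
\end{align}
Fix a small $r_0$ and a radial cutoff $\chi$ which equals $1$ on $B_{r_0}$ and is supported in $B_{2r_0}$. Set
\begin{align*}
\Phi=\chi^2\rho,\qquad\beta=\tfrac12\,d\bar x\wedge dx,\qquad\Theta_i(\tau)=\int_{\Sigma^i_{-\tau}}\Phi\,d\mu,\qquad G_i(\tau)=\int_{\Sigma^i_{-\tau}}\Phi\,\beta\in\im\mathbb{H}.
\end{align*}
The area ratio bound gives $\int\Phi r^k\,d\mu\leq C\tau^{k/2}$ and $\int\abs{\mathcal{P}\Phi}\,d\mu\leq C$.

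On a complex line $L\subset\mathbb{H}$ we have $\beta=\gamma(L)\,d\mu$, where $\gamma(L)=x^{-1}\bi x$ for any nonzero $x\in L$. This is the Hopf map, which is injective on lines. Thus the Gaussian integral of $\beta$ over a cone $L_1+L_2$ is $\gamma(L_1)+\gamma(L_2)$. It has norm less than $2$ exactly when the lines are transverse.

\begin{theorem}\label{thm:node}
Suppose $a<0$ and $p_i$ is a singular point of $F^i$ at time $0$. Suppose the limit $Z$ has at $p$ either multiplicity at most one or a node. Then $p$ is a node, and there are $r_0,\tau_0,\kappa,C>0$ such that for all large $i$ and all $0<\tau\leq\tau_0$:
\begin{itemize}
\item[(1)] $\Sigma^i_{-\tau}\cap\{\sqrt\tau\leq r\leq r_0\}$ consists of two annuli, on which $\abs{\bB}\leq C/r$ and $\abs{\nabla r}\geq\frac12$;
\item[(2)] $\Sigma^i_{-\tau}\cap B_{r_0}$ is connected;
\item[(3)] $\abs{G_i(\tau)}\leq2-\kappa$.
\end{itemize}
\end{theorem}

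By the coarea formula, each annulus in (1) contains a level circle of $r$, with $\sqrt\tau\leq r\leq2\sqrt\tau$, of length at most $C\sqrt\tau$. We call these circles \emph{vanishing loops}.

The key to the theorem is that $G'$ is quadratic in quantities which vanish on holomorphic cones. The use of the Hopf projection is borrowed from the study of tangent cones of holomorphic and semicalibrated cycles \cite{Kin,PR}. Here the projection is taken with respect to the variable structure $J$.

\begin{lem}\label{lem:drift}
Let $\tau\leq r_0^2$, and suppose that $\abs{\bB}\leq C_0/r$ on $\Sigma_{-\tau}\cap\{\sqrt\tau\leq r\leq2r_0\}$. Then
\begin{align*}
\abs{G'(\tau)}\leq C\mathcal{E}(\tau),\qquad\mathcal{E}=1+\int\Phi\left(\Big(1+\frac{r^4}{\tau^2}\Big)\abs{\nabla J}^2+\frac{\abs{x^\perp}^2}{\tau^2}\right)d\mu .
\end{align*}
\end{lem}

\begin{proof}
We write $\approx$ for equality up to $O(\mathcal{E})$. All terms containing derivatives of $\chi$ are bounded.

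Put $\phi=\bH+x^\perp/2\tau$ and $\sigma=r\,dr$. Then $\int\Phi\abs{\phi}^2\leq C\mathcal{E}$ and $d\rho=-\rho\sigma/2\tau$. The form $\beta$ is closed, and $2\tau\,\partial_t(\rho\beta)$ is the Lie derivative of $\rho\beta$ along $x$. Hence Cartan's formula gives
\begin{align*}
\frac{dG}{dt}\approx-\frac1{2\tau}\int\Phi\,\iota_\phi(\sigma\wedge\beta)=\frac1{2\tau}\int\Phi\Big(\beta(\phi,Jx^\top)-\langle x^\perp,\phi\rangle\beta(e_1,e_2)\Big)d\mu .
\end{align*}
By \eqref{eq:dx}, $\beta(V,W)=\im(\bar VW)+O(r^2\abs{V}\abs{W})$. Terms of size $\abs{x^\perp}\abs{\phi}/\tau$ or $r^3\abs{\phi}/\tau$ contribute $O(\mathcal{E})$. So
\begin{align}\label{eq:G1}
\frac{dG}{dt}\approx\frac1{2\tau}\int\Phi\im(\bar\phi Jx)\,d\mu=\frac1{2\tau}\int\Phi\im(\bar\bH Jx)\,d\mu+\frac1{4\tau^2}\int\Phi\im(\bar xJx^\perp)\,d\mu .
\end{align}
If $\int_{B_{\sqrt\tau}}\abs{\bH}^2\geq1$, then $1/\tau\leq C\mathcal{E}$, and the lemma follows from \eqref{eq:G1} and the Cauchy-Schwarz inequality. So assume $\int_{B_{\sqrt\tau}}\abs{\bH}^2<1$.

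Consider the $\im\mathbb{H}$-valued $1$-form $\vartheta=\bar x\,J\,dJ\,x$ on the surface, and write $v_k=\nabla_{e_k}J$. We have $e_2=Je_1$ and $Jv_k=-v_kJ$. Together with \eqref{eq:H}, this gives
\begin{align*}
\bar e_1Jv_2-\bar e_2Jv_1=-\sum_k\bar e_kv_k=\bar\bH J,\qquad Jv_1e_2-Jv_2e_1=\sum_kv_ke_k=-J\bH .
\end{align*}
Therefore
\begin{align*}
d\vartheta(e_1,e_2)=2\im(\bar\bH Jx)+O\big(r^2\abs{\nabla J}^2+r^3\abs{\nabla J}\big).
\end{align*}
Also $(\sigma\wedge\vartheta)(e_1,e_2)=\vartheta(Jx^\top)$. Integrating by parts in \eqref{eq:G1}, we obtain
\begin{align}\label{eq:G2}
\frac{dG}{dt}\approx\frac1{8\tau^2}\int\Phi\Big(\vartheta(Jx^\top)+2\im(\bar xJx^\perp)\Big)d\mu .
\end{align}

Now let $\gamma=x^{-1}Jx$, a map to $\mathbb{S}^2$ defined where $x\neq0$. Let $q^\sharp$ denote the component of a quaternion $q$ orthogonal to $1$ and $\gamma$. From $d\gamma=x^{-1}dJ\,x+[\gamma,x^{-1}dx]$ we get
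\begin{align*}
\gamma\,d\gamma=r^{-2}\vartheta-2(x^{-1}dx)^\sharp .
\end{align*}
We have $x^{-1}Jx^\top=\gamma-x^{-1}Jx^\perp$. The quaternion $\bar xJx^\perp$ is imaginary, and its $\gamma$-component is $\abs{x^\perp}^2$. Hence
\begin{align*}
r^2(\gamma\,d\gamma)(Jx^\top)=\vartheta(Jx^\top)+2\im(\bar xJx^\perp)-2\abs{x^\perp}^2\gamma+O(r^4).
\end{align*}
Comparing with \eqref{eq:G2} and slicing by $\Gamma_s=\Sigma_{-\tau}\cap\{r=s\}$, we arrive at
\begin{align}\label{eq:G3}
\frac{dG}{dt}\approx\frac1{8\tau^2}\int\Phi r^2\,\sigma\wedge\gamma\,d\gamma=\frac1{8\tau^2}\int_0^{2r_0}\Phi(s)s^3\Big(\int_{\Gamma_s}\gamma\,d\gamma\Big)ds .
\end{align}

For almost every $s$, the slice $\Gamma_s$ is a union of closed curves. On each of them we may subtract a constant from the first factor $\gamma$. Thus
\begin{align*}
\abs{\int_{\Gamma_s}\gamma\,d\gamma}\leq\Big(\int_{\Gamma_s}\abs{d\gamma}\Big)^2\leq\int_{\Gamma_s}\abs{\nabla r}\int_{\Gamma_s}\frac{\abs{d\gamma}^2}{\abs{\nabla r}} .
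\end{align*}
The divergence theorem and our two bounds on $\bH$ give
\begin{align*}
s\int_{\Gamma_s}\abs{\nabla r}\leq Cs^2+\int_{B_s}r\abs{\bH}\,d\mu\leq Cs^2 .
\end{align*}
A unit tangent vector has distance $\abs{x^\perp}/r$ from the plane spanned by $x$ and $Jx$. Hence
\begin{align*}
\abs{d\gamma}\leq C\left(\abs{\nabla J}+\abs{x^\perp}/r^2+r\right).
\end{align*}
By the coarea formula, the right side of \eqref{eq:G3} is at most $C\tau^{-2}\int\Phi r^4\abs{d\gamma}^2d\mu\leq C\mathcal{E}$ in norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:node}]
Let $\Theta_Z$ and $G_Z$ be the corresponding integrals over $Z$. By Lemma \ref{lem:compact}, they are the limits of $\Theta_i$ and $G_i$, locally uniformly in $\tau>0$.

\emph{Step 1: cones at all scales.} By \eqref{eq:mono}, $\Theta_i(\tau)\leq\Theta_i(\tau')+C\tau'$ for $\tau\leq\tau'$. By White's theorem, $\Theta_i(0+)\geq1+\varepsilon_*$. So $Z$ has multiplicity greater than one at $p$, and $p$ is a node. It follows that $\limsup\Theta_i(\tau_i)\leq2$ whenever $\tau_i\to0$.

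For any such $\tau_i$, the parabolic rescalings by $\tau_i^{-1/2}$ about $(p_i,0)$ are asymptotically holomorphic. So they subconverge to a holomorphic cycle in $\mathbb{H}$. If $\tau_i\to0$ fast enough, all Gaussian density ratios of this cycle at the origin equal $\lim\Theta_i(0+)$. This number is then a multiplicity, so it is an integer. Hence $\Theta_i(0+)\to2$.

Consequently, for \emph{every} sequence $\tau_i\to0$ the limit has constant density ratio $2$. It is therefore a cone $L_1+L_2$, and $G_i(\tau_i)\to\gamma(L_1)+\gamma(L_2)$.

\emph{Step 2: exterior estimates.} Choose $r_0$ so small that $Z\cap B_{3r_0}$ consists of two discs meeting only at $p$, with $\abs{\nabla r}\geq\frac34$ away from $p$. Choose $\kappa>0$ and $\tau_0<\min\{r_0^2/4,\abs{a}/2\}$ so that $\abs{G_Z}\leq2-2\kappa$ on $(0,\tau_0]$. Let $\sigma_i\geq0$ be the least number such that $\abs{G_i}\leq2-\kappa$ on $(\sigma_i,\tau_0]$. Then $\sigma_i\to0$. We claim that for large $i$,
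\begin{align}\label{eq:ext}
\abs{\bB}\leq C/r,\quad\abs{\nabla r}\geq\tfrac12\qquad\text{when }\sigma_i<\tau\leq\tau_0,\ \sqrt\tau\leq r\leq2r_0 .
\end{align}
Otherwise take points at distances $s_i$ from $p_i$ where this fails. If $s_i\not\to0$, we contradict the smooth convergence to $Z$. If $s_i\to0$, rescale by $1/s_i$. Since $\abs{G_i(s_i^2)}\leq2-\kappa$, the limit cone consists of two transverse lines. The convergence is then smooth away from the origin, which is again a contradiction.

\emph{Step 3: the integral of $\mathcal{E}$.} Fix $\tau_1\leq\tau_0$. The constants below do not depend on $\tau_1$, and $o(1)$ refers to $i\to\infty$. Applying \eqref{eq:mono} with $\Psi=\Phi$, first to $f=1-\lambda_1$ and then to $f=1$, we find
\begin{align}\label{eq:diss}
\int_0^{\tau_1}\!\!\int\Phi\abs{\nabla J}^2=o(1),\qquad\int_0^{\tau_1}\!\!\int\Phi\frac{\abs{x^\perp}^2}{\tau^2}\leq C\big(\Theta_Z(\tau_1)-2+\tau_1\big)+o(1).
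\end{align}

To gain the weight $r^4/\tau^2$, put $y=r^2/\tau$. Let $h(y)$ be a nondecreasing function with $\sqrt h$ smooth, $h=0$ for $y\leq1$, and $h=y^2$ for $y\geq2$. Since $\partial_ty+2\langle\bar\nabla\log\rho,\bar\nabla y\rangle=-y/\tau$, we have
\begin{align*}
\mathcal{P}(\tau\rho h)\leq\rho\big(-h-yh'+C(1+y)+Cr^2h\big).
\end{align*}
We may assume that $r_0$ was chosen with $4Cr_0^2\leq\frac12$ for this constant, which depends only on $h$ and the ambient geometry. On the support of $\chi h$, \eqref{eq:heat} and \eqref{eq:ext} give $(\partial_t-\Delta)\abs{\nabla J}^2\leq Cr^{-2}\abs{\nabla J}^2$. Also $\tau h/r^2\leq Cy$. Thus \eqref{eq:mono} yields, for $\tau>\sigma_i$,
\begin{align*}
\frac{d}{dt}\int\tau\Phi h\abs{\nabla J}^2d\mu\leq\int\Phi\Big(C-\frac{y^2}{4}\Big)\abs{\nabla J}^2d\mu+C .
\end{align*}
At $\tau=\tau_1$ the integral on the left is $o(1)$, by smooth convergence to $Z$. Integrating in time and using \eqref{eq:diss}, we conclude that
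\begin{align*}
\limsup_{i\to\infty}\int_{\sigma_i}^{\tau_1}\mathcal{E}\,d\tau\leq C\big(\Theta_Z(\tau_1)-2+\tau_1\big).
\end{align*}

\emph{Step 4: conclusion.} The right side tends to $0$ with $\tau_1$. By Lemma \ref{lem:drift} we may therefore fix $\tau_1$ so that $\abs{G_i}\leq2-\frac32\kappa$ on $(\sigma_i,\tau_1]$ for large $i$. This forces $\sigma_i=0$, which is (3). Statement (1) follows from \eqref{eq:ext}, because $\Sigma^i_{-\tau}\cap\partial B_{r_0}$ consists of two circles.

For (2), note that $\Sigma^i_{-\tau}\cap B_{r_0}$ changes by an isotopy as $\tau$ varies. It has no closed component, since $\omega_1$ is exact on the ball and positive on the surface. If it were disconnected, it would split into two proper flows in the ball. By (1), both would reach $(p_i,0)$. Their densities would be at least $1$, with sum $2+o(1)$. By White's theorem both would be regular at $(p_i,0)$, contrary to our assumption.
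\end{proof}

\section{Lagrangian neck pinches can be perturbed away}

\begin{proof}[Proof of Theorem \ref{thm:remove}]
\emph{Step 1: the flow near a pinch.} Let $p$ be a singular point, and let $J(p)$ be the limit of the phase there. When working near $p$ we rotate $(\omega_1,\omega_2)$ so that $J(p)=\bi$. This does not change $\omega_3$. The rescalings at $(p,T)$ are then asymptotically holomorphic.

Apply Theorem \ref{thm:node} to a sequence of rescalings that converges to the given pair of planes, fix one large index, and scale back. We obtain $r_1>0$ with the following property. For $T-t<r_1^2$, the set $\Sigma_t\cap B_{r_1}(p)$ is connected. Its part outside $B_{\sqrt{T-t}}(p)$ consists of two annuli, on which $\abs{\bB}\leq C/d(p,\cdot)$.

In particular $p$ is an isolated singular point, so there are finitely many. By Theorem \ref{thm:node}(3), every tangent flow at $(p,T)$ is a pair of transverse planes. Hence, in every small spherical shell about $p$, the surfaces $\Sigma_t$ converge smoothly to an embedded surface as $t\to T$.

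Choose a small $r_2$ such that the balls $B_{2r_2}(p)$ are disjoint and $\langle J,J(p)\rangle\geq\frac34$ in them for $t\geq T-r_2^2$. Let $\chi_p$ be a cutoff supported in $B_{2r_2}(p)$ and equal to $1$ on $B_{r_2}(p)$. The curvature is bounded outside the smaller balls. So for large $K$, by \eqref{eq:heat}, the function
\begin{align}\label{eq:super}
v=e^{Kt}\Big(1-\sum_p\chi_p\big(1-\langle J,J(p)\rangle\big)\Big)
\end{align}
is a supersolution of $(\partial_t-\Delta)w=\abs{\nabla J}^2w$ on $[T-r_2^2,T)$. It is bounded above and below by positive constants. Thus every solution $w$ of this equation satisfies
\begin{align}\label{eq:w}
\sup_{[t_1,T)}\abs{w}\leq C\max\abs{w(\cdot,t_1)}\qquad\text{for all }t_1\in[T-r_2^2,T),
\end{align}
with $C$ independent of $t_1$.

\emph{Step 2: the functionals $\ell_p$.} Let $F^\delta$ be the flow from $F_0^\delta$. It depends smoothly on $\delta$ on compact subintervals of $[0,T)$. Put
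\begin{align*}
V_t=\big(\partial_\delta F^\delta\big)^\perp\big\vert_{\delta=0},\qquad\xi_t=\iota_{V_t}\omega_3\vert_{\Sigma_t},\qquad w=\partial_\delta\lambda_3^\delta\big\vert_{\delta=0}.
\end{align*}
Then $d\xi_t=w\,d\mu$. Since $\lambda_3\equiv0$ for $\delta=0$, we have $(\partial_t-\Delta)w=\abs{\nabla J}^2w$. So $w$ is bounded, by \eqref{eq:w}.

Fix $p$, a primitive $\alpha$ of $\omega_3$ near $p$, and one of the two annuli, $U_t$, depending continuously on $t$. Let $\psi_r=\psi(d(p,\cdot)/r)$, where $\psi$ increases from $0$ to $1$ and $\psi'$ is supported in $(1,2)$. For small $r$ and $t\geq T-r^2$, define
\begin{align*}
Q^\delta(r,t)=\int_{U^\delta_t}d\psi_r\wedge\alpha .
\end{align*}
Here $U_t^\delta$ is the corresponding annulus of $F^\delta$ in the shell $B_{2r}(p)\setminus B_r(p)$. This makes sense as long as $F^\delta$ is smoothly close to $F$ in the shell. In that case Lemma \ref{lem:period} gives
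\begin{align}\label{eq:Qt}
\abs{\partial_tQ^\delta(r,t)}\leq C\max\abs{\lambda_3^\delta(\cdot,t)},
\end{align}
with $C$ independent of $r$. For $\delta=0$, the quantity $Q^0(r,t)$ is therefore constant in $t$. By Stokes' theorem it equals the integral of $\alpha$ over a vanishing loop. Hence $Q^0=0$.

Let
\begin{align*}
q(r,t)=\partial_\delta Q^\delta(r,t)\big\vert_{\delta=0}=\int_{U_t}d\psi_r\wedge\xi_t .
\end{align*}
From \eqref{eq:Qt} we get $\abs{\partial_tq}\leq C\max\abs{w(\cdot,t)}$. For $r/2\leq r'\leq r$, Stokes' theorem gives $\abs{q(r,t)-q(r',t)}\leq Cr^2\max\abs{w(\cdot,t)}$. Summing over dyadic scales and using \eqref{eq:w}, we see that $\ell_p(V)=\lim_{r\to0}q(r,T-r^2)$ exists, and
\begin{align}\label{eq:ell}
\abs{\ell_p(V)-q(r,T-r^2)}\leq Cr^2\max\abs{w(\cdot,T-r^2)}.
\end{align}
Here $C$ is independent of $r$ and $V$. In particular $\ell_p$ is a continuous linear functional.

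\emph{Step 3: $\ell_p\neq0$.} Fix a small $r$ and put $t_1=T-r^2$. Let $\Gamma=U_{t_1}\cap\partial B_r(p)$. We claim that there is a $1$-form $\xi$ on $\Sigma$ with
\begin{align*}
\abs{\int_{U_{t_1}}d\psi_r\wedge\xi}=1,\qquad\abs{d\xi}\leq C,
\end{align*}
where $C$ is independent of $r$.

If $\Gamma$ is not null-homologous, take $\xi$ closed with period $1$ on $\Gamma$. Otherwise $\Gamma$ separates its component of $\Sigma$. Since $\Sigma_{t_1}\cap B_{r_1}(p)$ is connected, the parts of the two annuli outside $B_{r_1/2}(p)$ lie on opposite sides of $\Gamma$. Take $\xi$ with $d\xi$ supported in these two parts, with integrals $1$ and $-1$. This proves the claim.

The field $V_t$ solves the linearized MCF, a linear parabolic system with smooth coefficients on $\Sigma\times[0,t_1]$. The adjoint system has the backward uniqueness property \cite{LM}. By the Hahn-Banach theorem, the map $V_0\mapsto V_{t_1}$ therefore has dense range in $C^\infty$.

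Since $\Sigma_{t_1}$ is Lagrangian, every $1$-form on it comes from a normal field. So we can choose $V$ with $\xi_{t_1}$ as close to $\xi$ as we wish. Then \eqref{eq:ell} gives $\abs{\ell_p(V)}\geq\frac12-Cr^2>0$ for small $r$.

\emph{Step 4: the perturbed flows.} Suppose that $\ell_p(V)\neq0$ for all $p$, and that the conclusion fails. The maximal time is lower semicontinuous. So there are nonzero $\delta_i\to0$ such that the flows $F^i=F^{\delta_i}$ have maximal times $T_i\to T$.

Fix a small $r$. We first show that, for large $i$, the curvature of $F^i$ is uniformly bounded outside $\bigcup_pB_r(p)$ up to time $T_i$. Near $\partial B_r(p)$, the Gaussian density ratios of $F$ are close to $1$ at a small fixed scale. The same then holds for $F^i$, and White's theorem gives a curvature bound there up to time $T_i$. Outside the balls we have $(\partial_t-\Delta)\abs{\bB}^2\leq C(1+\abs{\bB}^4)$. The maximum principle, started at a fixed time sufficiently close to $T$, gives the bound there too.

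It follows that $F^i$ converges smoothly to $F$ outside the balls, uniformly up to time $T_i$. Apply the minimum principle to $\langle J^i,J(p)\rangle$ in $B_r(p)$. It gives
\begin{align}\label{eq:phase}
\lim_{r\to0}\ \limsup_{i\to\infty}\ \sup_{B_r(p)\times[T-r^2,T_i)}\abs{J^i-J(p)}=0 .
\end{align}
Consequently the function \eqref{eq:super}, formed with $J^i$ and a larger fixed $K$, is a supersolution along $F^i$ for large $i$. At time $T-r_2^2$ we have $\abs{\lambda_3^i}\leq C\abs{\delta_i}$. Therefore
\begin{align}\label{eq:l3}
\abs{\lambda_3^i}\leq C\abs{\delta_i}\qquad\text{on }[T-r_2^2,T_i).
\end{align}
Combining \eqref{eq:Qt}, \eqref{eq:ell} and \eqref{eq:l3}, we obtain for each small $r$ and all sufficiently large $i$
\begin{align}\label{eq:Q}
\abs{Q^{\delta_i}(r,t)-\delta_i\ell_p(V)}\leq Cr^2\abs{\delta_i}\qquad\text{for }T-r^2\leq t<T_i,
\end{align}
with $C$ independent of $r$ and $i$.

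Let $p_i$ be a singular point of $F^i$. After passing to a subsequence, $p_i$ converges to one of the points $p$. Choose $r_i\to0$ so slowly that
\begin{itemize}
\item \eqref{eq:Q} holds with $r=r_i$, while $d(p_i,p)=o(r_i)$ and $\abs{T_i-T}=o(r_i^2)$;
\item the flows $F^i$ on $[T-r_i^2,T_i)$, rescaled by $1/r_i$, are asymptotically holomorphic and subconverge to a pair of transverse planes.
\end{itemize}
This is possible by \eqref{eq:phase} and Step 1.

By Theorem \ref{thm:node} and the smooth convergence away from the origin, for large $i$ the annulus $U_t^{\delta_i}$ continues inwards as an annulus ending in a vanishing loop. The length of this loop tends to $0$ as $t\to T_i$. Stokes' theorem and \eqref{eq:l3} give
\begin{align*}
\limsup_{t\to T_i}\abs{Q^{\delta_i}(r_i,t)}\leq\limsup_{t\to T_i}\int_{B_{2r_i}(p)}\abs{\lambda_3^i}\,d\mu\leq Cr_i^2\abs{\delta_i}.
\end{align*}
Together with \eqref{eq:Q}, this yields $\abs{\ell_p(V)}\leq Cr_i^2\to0$, a contradiction.
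\end{proof}

\section{Long time existence and convergence near a nodal curve}

\begin{proof}[Proof of Theorem \ref{thm:conv}]
Fix $A$, and consider a sequence of hyperk\"ahler structures and smoothings satisfying the hypotheses with $\varepsilon_i\to0$. It suffices to prove the conclusion for large $i$ along a subsequence, so we may assume that the structures converge. Let $T_i$ be the maximal times. We often omit the index $i$.

The area ratios are uniformly bounded. By \eqref{eq:heat} and the minimum principle, $\lambda_1\to1$ uniformly in space and time. By adjunction, $D_1^2=D_2^2=-2$, so $D\cdot D_1=D\cdot D_2=-1$. Hence any positive holomorphic cycle for $g_0$ in the class $[D]$ contains both curves, and so equals $D$. Thus, on any sequence of time intervals of bounded length, the limit in Lemma \ref{lem:compact} is $D$.

\emph{Step 1: an invariant cone.} For a unit vector $v$ in the span of $\bj$ and $\bk$, write $\lambda_v=\langle J,v\rangle$, and let $\omega_v$ be the corresponding K\"ahler form. By \eqref{eq:norm}, $\int_{\Sigma_t}\omega_v=0$. Set
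\begin{align*}
f_v=\frac{\lambda_v^2}{2\lambda_1-1},\qquad m_v(t)=\max_{\Sigma_t}\sqrt{f_v},\qquad a_v(t)=\int_{\Sigma_t}\psi\,\omega_v .
\end{align*}
Here $\psi:M\to[0,1]$ is smooth, equal to $1$ on $D_1\setminus B_r(p)$ and to $0$ on $D_2$. The radius $r$ is chosen below. The function $(u,y)\mapsto u^2/y$ is convex, and $\lambda_1\geq2\lambda_1-1$. So \eqref{eq:heat} shows that $f_v$ is a subsolution of the heat equation, and $m_v$ is nonincreasing.

Take any times $t_i<T_i$, any vectors $v=v_i$ with $m=m_{v}(t_i)>0$, and a fixed $K\geq2$. The functions $\lambda_v(\cdot,t_i+s)/m$ are bounded by $1$ and solve the linear equation in \eqref{eq:heat}. For $s>0$, as long as the flows exist, they subconverge smoothly away from $p$ to a bounded solution $u$ of the heat equation on $D\setminus\{p\}$.

Since $u$ is bounded, the singularity at $p$ is removable on each $D_k$. So $U=\int_{D_1}u=-\int_{D_2}u$ is constant in $s$, and $u$ tends exponentially to its mean value on each $D_k$. By Lemma \ref{lem:period}, the functions $s\mapsto a_v(t_i+s)/m$ are equicontinuous up to $s=0$. (If $T_i-t_i\to0$, we simply take $U=\lim a_v(t_i)/m$.) Using also the mean value inequality for $f_v$, we obtain
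\begin{align}
\limsup_{i\to\infty}\ \sup_{0\leq s\leq K}\abs{\frac{a_v(t_i+s)}{m}-U}&\leq C_1r^2,\label{eq:a}\\
\limsup_{i\to\infty}\frac{m_v(t_i+K)}{m}&\leq C_1\big(\abs{U}+e^{-\nu K}\big),\label{eq:m}
\end{align}
where only times less than $T_i$ are considered. The constants $C_1,\nu>0$ depend only on $D$ and $g_0$, and $C_1r^2$ bounds the area of $D\cap B_r(p)$.

Put $N=\max\{2A,100C_1\}$. Fix $r$ with $C_1r^2N\leq\frac1{100}$, and $K$ with $Ne^{-\nu K}\leq1$. Call $v$ \emph{charged} at time $t$ if $0<m_v(t)\leq N\abs{a_v(t)}$. If $v$ is charged at $t_i$, then $\abs{U}\geq0.99/N$. If it is not, then $\abs{U}\leq1.01/N$.

Arguing by contradiction with \eqref{eq:a} and \eqref{eq:m}, we conclude that the following holds for large $i$, for all $v$ and $t$, as long as the flow exists.
\begin{itemize}
\item[(a)] If $v$ is charged at $t$, then $\abs{a_v(t+s)}\geq\frac12\abs{a_v(t)}$ for $0\leq s\leq K$, and $v$ is charged at $t+K$.
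\item[(b)] If $v$ is not charged at $t$, then $m_v(t+K)\leq\frac12m_v(t)$.
\end{itemize}

Write $m_3,a_3$ for the case $v=\bk$. The difference between $a_3(0)$ and $\int_{\Sigma_0^+}\omega_3$ is at most $(C_1r^2+o(1))m_3(0)$. So \eqref{eq:cone} gives $0<m_3(0)<N\abs{a_3(0)}$. By (a) and induction,
\begin{align}\label{eq:charge}
m_3(t)\leq2N\abs{a_3(t)},\qquad\abs{a_3(t)}\geq2^{-1-t/K}\abs{a_3(0)}>0\qquad\text{for all }t<T_i .
\end{align}

\emph{Step 2: essential loops are not short.} There are $l_0,C_2>0$ such that every loop in $M$ of length $l\leq l_0$ bounds a disc of area at most $C_2l^2$. Call a simple loop in the sphere $\Sigma_t$, of length $l\leq l_0$, \emph{essential} if both of its sides have area greater than $2C_2l^2$. We claim that there is $c_1>0$ such that, for large $i$ and all $t$,
\begin{align}\label{eq:loop}
l^2\geq c_1\abs{a_3(t)}\qquad\text{for every essential loop.}
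\end{align}

Otherwise there are essential loops with $l_i^2=o(\abs{a_3(t_i)})$. Close up the two sides $\Omega_1,\Omega_2$ by a small disc. Both resulting cycles have positive $\omega_1$-area, so they are homologically nontrivial. They subconverge, as currents and as measures, to nonzero holomorphic cycles with sum $D$. So we may assume that $\Omega_1\to D_1$.

For large $i$, the closed up $\Omega_1$ is then homologous to $D_1$. By \eqref{eq:norm}, $\abs{\int_{\Omega_1}\omega_3}\leq C_2l_i^2$. Hence, by \eqref{eq:charge},
\begin{align*}
\abs{a_3}\leq C_2l_i^2+m_3\int\abs{\psi-1_{\Omega_1}}\,d\mu\leq C_2l_i^2+\big(C_1r^2+o(1)\big)m_3\leq\Big(\frac1{50}+o(1)\Big)\abs{a_3},
\end{align*}
which is absurd.

\emph{Step 3: long time existence.} Suppose that $T_i<\infty$ for infinitely many $i$, and let $p_i$ be singular points. If $T_i$ is bounded away from $0$, apply Theorem \ref{thm:node} on a final time interval of fixed length. The limit there is $D$.

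If $T_i\to0$, first rescale by $T_i^{-1/2}$ about $p_i$. By the definition of a smoothing, the rescaled initial surfaces subconverge to the empty set, a line, or a translate of a conic $\{z_1z_2=c'\}$, with multiplicity one. So Theorem \ref{thm:node} applies in this case too.

In either case, for a fixed large $i$ we obtain vanishing loops whose lengths tend to $0$ as $t\to T_i$. By Theorem \ref{thm:node}(2), the outer parts of the two annuli lie on opposite sides of such a loop. Thus these loops are essential for $t$ close to $T_i$. This contradicts \eqref{eq:charge} and \eqref{eq:loop}. Hence $T_i=\infty$ for large $i$.

\emph{Step 4: the phase converges.} Fix a large $i$. By \eqref{eq:mono} with $f=1-\lambda_1$ and $\Psi=1$, we have $\int_0^\infty\int\abs{\nabla J}^2<\infty$.

Suppose that $m_3(t)\not\to0$. By \eqref{eq:charge} and \eqref{eq:loop}, the lengths of essential loops are then bounded below, uniformly in $t$. Consider a domain $\Omega\subset\Sigma_t$ whose boundary has small total length $l$. Each boundary loop bounds a small disc, and these discs are nested or disjoint. Their complement is connected, so it lies in $\Omega$ or in $\Sigma_t\setminus\Omega$. Hence one of these two sets has area at most $2C_2l^2$.

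The Cheeger constant of $\Sigma_t$ is therefore bounded below. Since $\lambda_3$ has mean zero, $\int\lambda_3^2\leq C\int\abs{\nabla J}^2$. The right side tends to $0$ along a sequence of times. The mean value inequality then gives $m_3\to0$, a contradiction. Thus $\lambda_3\to0$ uniformly.

For each integer $k$, choose a unit vector $v_k$ with $a_{v_k}(kK)=0$. By (a), it is not charged at any of the times $0,K,\dots,kK$. By (b), $m_{v_k}(kK)\leq C2^{-k}$. All unit vectors near $\pm\bk$ are charged at time $0$, so $v_k$ stays away from $\pm\bk$. It follows that $m_{\bj}(kK)\to0$. Since $m_{\bj}$ is nonincreasing, $J\to\bi$ uniformly as $t\to\infty$.

\emph{Step 5: the limit.} By Lemma \ref{lem:compact}, every sequence of times tending to infinity has a subsequence along which $\Sigma_t$ converges to a cycle $Z$ in the class $[D]$. This cycle is holomorphic for the $i$-th structure.

For large $i$, it is reduced and irreducible. Otherwise we could write $Z=Z'+Z''$ with both summands nonzero. As in Step 2, the summands would subconverge to $D_1$ and $D_2$ as $i\to\infty$. Then $[D_1]$ would contain a holomorphic cycle for the $i$-th structure, contrary to $\int_{D_1}\omega_2\neq0$.

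Since $Z^2=-2$, the adjunction formula shows that $Z$ is a smooth rational curve. It is the only holomorphic cycle in its class, because $Z^2<0$. By Lemma \ref{lem:compact}, the whole flow converges smoothly to $Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lag}]
Take $A=2/\min_k\operatorname{Area}(D_k)$, and let $\Sigma_0$ be a Lagrangian $\varepsilon$-smoothing with $\varepsilon$ small. Choose a smooth function $w$ of mean zero, close to a positive constant on most of $\Sigma_0^+$ and to a negative constant on most of its complement, with $\max\abs{w}<A\int_{\Sigma_0^+}w\,d\mu$. Choose a normal field $V$ with $d(\iota_V\omega_3)=w\,d\mu$.

The deformation of $\Sigma_0$ by $\delta V$ has $\lambda_3=\delta w+O(\delta^2)$. For small $\delta\neq0$ it is an $\varepsilon$-smoothing satisfying \eqref{eq:cone}, so Theorem \ref{thm:conv} applies. The limit has $J\equiv\bi$, so it is special Lagrangian.
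\end{proof}

We finish by showing that \eqref{eq:cone} excludes only a thin set of standard smoothings, and that it cannot be dropped.

\begin{eg}\label{eg:circle}
Consider the spheres $D_c$ with $\abs{c}=c_0$ small. Take a hyperk\"ahler structure as in Theorem \ref{thm:conv}, whose triple is within $c_0$ of a triple $(\omega_1^0,\omega_2^0,\omega_3^0)$ for $g_0$. Write $\omega_2^0+\sqrt{-1}\omega_3^0=b\,dz_1\wedge dz_2$ at $p$. On $D_c$ we have $\max\abs{\lambda_3}\leq Cc_0$. By Stokes' theorem and \eqref{eq:norm},
\begin{align*}
\int_{D_c^+}\omega_3=\pm2\pi\operatorname{Re}(bc)+o(c_0).
\end{align*}
So the flow from $D_c$ converges for all $c$ on the circle outside two arcs. The angles of these arcs can be made arbitrarily small, by taking $A$ large and then $c_0$ small.

However, the flow cannot converge smoothly to the holomorphic sphere for every $c$ on the circle. Suppose it did. Since $\min\lambda_1$ is nondecreasing in time, Dini's theorem shows that $J\to\bi$ uniformly in $c$. By Lemma \ref{lem:compact}, at some large time all the surfaces are smoothly close to the limit sphere.

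Fix a small ball $B$ about $p$. By Lemma \ref{lem:compact}, applied after rescaling when $t$ is small, the flows meet $\partial B$ at all times in two circles close to those of $D$. These circles are parametrized by $\arg z_1$ and $\arg z_2$. So at each time the parts inside $B$ form a bundle of annuli over the circle $\abs{c}=c_0$, trivialized along the boundary. Its monodromy does not depend on time. At time $0$ it is a Dehn twist, by the Picard-Lefschetz formula, whereas at large times it is trivial. This is a contradiction.
\end{eg}

\begin{thebibliography}{99}

\bibitem{BW} J. B. van den Berg, J. F. Williams, (In-)stability of singular equivariant solutions to the Landau-Lifshitz-Gilbert equation, European J. Appl. Math. 24 (2013).

\bibitem{CL} J. Chen, J. Li, Mean curvature flow of surface in 4-manifolds, Adv. Math. 163 (2001) 287--309.

\bibitem{CCMS} O. Chodosh, K. Choi, C. Mantoulidis, F. Schulze, Mean curvature flow with generic initial data, Invent. Math. 237 (2024).

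\bibitem{CM} T. H. Colding, W. P. Minicozzi II, Generic mean curvature flow I; generic singularities, Ann. of Math. 175 (2012) 755--833.

\bibitem{Eck} K. Ecker, Regularity theory for mean curvature flow, Birkh\"auser, Boston, 2004.

\bibitem{HL} X. Han, J. Li, The mean curvature flow approach to the symplectic isotopy problem, Int. Math. Res. Not. (2005), arXiv:math/0411284.

\bibitem{Hui} G. Huisken, Asymptotic behavior for singularities of the mean curvature flow, J. Differential Geom. 31 (1990) 285--299.

\bibitem{Joy} D. Joyce, Conjectures on Bridgeland stability for Fukaya categories of Calabi-Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow, EMS Surv. Math. Sci. 2 (2015) 1--62.

\bibitem{Kin} J. R. King, The currents defined by analytic varieties, Acta Math. 127 (1971) 185--220.

\bibitem{KT} K. Kunikawa, R. Takahashi, Convergence of mean curvature flow in hyper-K\"ahler manifolds, Pacific J. Math. 305 (2020).

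\bibitem{LW} N. C. Leung, T. Y. H. Wan, Hyper-Lagrangian submanifolds of hyperk\"ahler manifolds and mean curvature flow, J. Geom. Anal. 17 (2007) 343--364.

\bibitem{LM} J.-L. Lions, B. Malgrange, Sur l'unicit\'e r\'etrograde dans les probl\`emes mixtes paraboliques, Math. Scand. 8 (1960) 277--286.

\bibitem{LO} J. D. Lotay, G. Oliveira, Neck pinch singularities and Joyce conjectures in Lagrangian mean curvature flow with circle symmetry, J. Eur. Math. Soc.

\bibitem{LSS} J. D. Lotay, F. Schulze, G. Sz\'ekelyhidi, Neck pinches along the Lagrangian mean curvature flow of surfaces, arXiv:2208.11054.

\bibitem{Nev07} A. Neves, Singularities of Lagrangian mean curvature flow: zero-Maslov class case, Invent. Math. 168 (2007) 449--484.

\bibitem{PR} D. Pumberger, T. Rivi\`ere, Uniqueness of tangent cones for semicalibrated integral 2-cycles, Duke Math. J. 152 (2010) 441--480.

\bibitem{QS} H. Qiu, L. Sun, Mean curvature flow of surfaces in a hyperk\"ahler 4-manifold, arXiv preprint, 2019.

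\bibitem{Sei} P. Seidel, Lagrangian two-spheres can be symplectically knotted, J. Differential Geom. 52 (1999) 145--171.

\bibitem{Smo} K. Smoczyk, A canonical way to deform a Lagrangian submanifold, arXiv:dg-ga/9605005.

\bibitem{Sze} G. Sz\'ekelyhidi, Generic neck pinch singularities along 2D Lagrangian mean curvature flow, arXiv:2602.15771.

\bibitem{TY} R. P. Thomas, S.-T. Yau, Special Lagrangians, stable bundles and mean curvature flow, Comm. Anal. Geom. 10 (2002) 1075--1113.

\bibitem{Wan} M.-T. Wang, Mean curvature flow of surfaces in Einstein four-manifolds, J. Differential Geom. 57 (2001) 301--338.

\bibitem{Whi} B. White, A local regularity theorem for mean curvature flow, Ann. of Math. 161 (2005) 1487--1519.

\end{thebibliography}

\end{document}
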